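# Uniqueness at $p_u$ and the free minimal spanning forest beyond planar graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Percolation on a nonamenable planar Cayley graph has a unique infinite cluster at the uniqueness threshold $p_u$. We prove that the same happens, with $p_u<1$, on Cayley graphs of a large family of non-planar groups. Every finitely generated group embeds in a group of this family, and the family contains hyperbolic groups with infinite Kazhdan subgroups. On these examples the free minimal spanning forest has infinitely many trees. This disproves a conjecture of Benjamini and Schramm in the case $p_u<1$, which had remained open. The proof uses a gluing lemma, in the spirit of those developed for slabs, to carry a planar argument over to these graphs.

## 1. Introduction

Bernoulli bond percolation on a Cayley graph has two thresholds. Infinite clusters appear at $p_c$, and they merge into one at $p_u$. Recent preprints show that there is no infinite cluster at $p_c$ when $p_c<1$ [O1], and that $p_c<p_u$ on every nonamenable Cayley graph [O2]. The number of infinite clusters at $p_u$ is less well understood. Which graphs have exactly one is a question that goes back to [BS96] and [L].

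Most known results give infinitely many. This is the case for nonamenable products [P], for Kazhdan groups [LS], and for nonamenable groups with an amenable $wq$-normal subgroup of exponential growth [HP]. Uniqueness at $p_u$ is trivial when $p_u=1$. For $p_u<1$ it was proved by Benjamini and Schramm [BS01] for nonamenable planar graphs, using duality. To our knowledge no other examples were known; see the account in [HP]. The purpose of this paper is to prove uniqueness at $p_u<1$ on groups that are far from planar (Theorem 2.4).

The question is tied to the free minimal spanning forest (FMSF). Benjamini and Schramm conjectured that a nonamenable Cayley graph has uniqueness at $p_u$ if and only if its FMSF is connected [LPS, Conjecture 6.1]. The "if" direction was proved in [LPS]. Hutchcroft and Pan [HP] observed that the converse fails for certain free products, where $p_u=1$, and recorded the case $p_u<1$ as open. We show that it fails there too (Corollary 2.5).

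Our starting point is the work of Newman, Tassion and Wu [NTW], who proved that the minimal spanning forest of a slab is a single tree. In a slab, two paths can cross without meeting. Building on Duminil-Copin, Sidoravicius and Tassion [DST], they get around this with gluing lemmas: when a planar projection forces a path to pass near a target many times, each passage is a chance to join the two locally. We apply this idea to graphs that project onto copies of the Farey graph. In our setting the gluing is carried out along an exploration, without counting preimages.

The other ingredient is the count of triple points behind the planar theorem [BLPS, BS01]. We phrase it in terms of von Neumann dimension, a tool brought to percolation by Gaboriau [G05]. In this form it tolerates crossings between clusters, provided they are rarer than triple points.

Section 2 gives the background, constructs the graphs and states the results. Section 3 proves the gluing lemma and the estimates that follow from it. Section 4 contains the dimension count and completes the proofs.

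## 2. Background and Main Result

### 2.1. The uniqueness threshold

Give the edges of a Cayley graph i.i.d. uniform labels in $[0,1]$. An edge is *$p$-open*, or simply *open*, if its label is at most $p$. We write $\mathbf P$ for the law of the labels, and $p_u$ for the infimum of those $p$ for which there is a.s. exactly one infinite open cluster.

**Proposition 2.1** ([HaP], [LS]). *On an infinite Cayley graph there is a.s. exactly one infinite cluster for every $p>p_u$. The same holds for every $p$ such that $\inf_{x,y}\mathbf P[x\leftrightarrow y]>0$.*

### 2.2. The free minimal spanning forest

The FMSF is obtained by deleting each edge that carries the largest label of some cycle.

**Proposition 2.2** ([LPS], [T]). *If a Cayley graph has infinitely many infinite clusters for all $p$ in some interval, then its FMSF has a.s. one tree or a.s. infinitely many trees.*

A group is *treeable* if it has an essentially free, probability-preserving action whose orbits are the components of a measurable acyclic graph. If the FMSF of a Cayley graph is a.s. connected, then the action on the labels shows that the group is treeable.

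**Proposition 2.3** ([G00], [AS]). *Subgroups of treeable groups are treeable. Infinite Kazhdan groups are not treeable, and neither is $N\times\mathbb Z^2$ when $N$ is finitely generated and nonamenable.*

### 2.3. Notation, conventions

Throughout the paper we fix:

- a nonamenable group $K$, with a finite symmetric generating set $T$ whose Cayley graph has $p_u<1$;
- an *undistorted* element $z\in K$, meaning that $|z^k|_T\ge c|k|$ for some $c>0$ and all $k$.

Let $F$ be the free group on $a,b$, and set
$$\Gamma=\langle K,a,b\mid aba^{-1}b^{-1}=z\rangle=F*_{\langle z\rangle}K .$$
Let $B_r$ be the ball of radius $r$ in $(K,T)$. Let $G=G_r$ be the Cayley graph of $\Gamma$ with generators $\{a,b,ab\}\cup(B_r\setminus\{1\})$, and let $D$ be its degree. We speak of *$F$-edges* and *$K$-edges* according to the generator. Constants $C$ depend only on $K,T,z$, while constants $C_r$ may also depend on $r$.

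**Hubs, sheets and faces.** The cosets $gK$ are called *hubs*. Contracting each hub to a point gives a graph $\hat G$ whose edges are the $F$-edges. The $F$-edges within a coset $gF$ form a subgraph of $\hat G$, called a *sheet*. The incidence graph of hubs and sheets is the Bass–Serre tree of $\Gamma$.

For $g\in\Gamma$, the paths $(g,ga,gab,g)$ and $(gz,gzb,gab,g)$ become triangles in $\hat G$. These triangles are the *faces*. They are the lifts of the two triangles in an ideal triangulation of the once-punctured torus. Each sheet is therefore a copy of the Farey graph: it consists of triangles glued along their sides in the pattern of a $3$-regular tree, the *dual tree*. We use three facts about this picture.

- **(G1)** Every cycle of $\hat G$ is a sum of face boundaries.
- **(G2)** The edges of a sheet at a given hub form a bi-infinite sequence in which consecutive edges share a face. The six $F$-edges at a vertex $x$ are consecutive in this sequence, and are followed by those at $xz$.
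- **(G3)** The group $F$ acts freely on the dual tree of its sheet. The quotient has two vertices joined by three edges.

**Arrows and fans.** If $M$ is a hub of a given sheet, $M^+$ denotes the set of $K$-edges of $M$ together with all edges of $G$ that $M$ separates from that sheet in the Bass–Serre tree.

An *arrow* $\vec e$ is an $F$-edge $e$ with a choice of one of its two faces, said to lie *ahead*. Its two *children* are the other sides of that face, pointing away from the face. The edge $e$ divides its sheet into two parts. Let $N(\vec e)$ consist of $e$, the $F$-edges of the part ahead, and the sets $M^+$ for all hubs $M$ of that part other than the two end hubs of $e$. This set of edges meets the rest of $G$ only at vertices of the two end hubs.

Let $L,L'$ be the end hubs of $\vec e$. The *fan* of $L$ is the sequence $f_0=e,f_1,f_2,\dots$ of edges of $N(\vec e)$ at $L$. Let $y_k$ be the endpoint of $f_k$ in $L$, and let $M_k$ be its other end hub, so that $M_0=L'$. Let $\vec g_k$ be the side $M_kM_{k+1}$ of the face $LM_kM_{k+1}$, pointing away from that face. Then
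$$N(\vec e)=\{f_0,f_1,\dots\}\sqcup N(\vec g_0)\sqcup M_1^+\sqcup N(\vec g_1)\sqcup M_2^+\sqcup\cdots. \tag{2.1}$$
Without the fan, these pieces form a chain. In particular, a path in $N(\vec e)$ from $M_0$ to $M_m$ that uses no $f_k$ visits each of $M_1,\dots,M_m$.

### 2.4. Uniqueness result

**Theorem 2.4.** *For all sufficiently large $r$, the graph $G_r$ satisfies $\frac12\le p_u\le\frac34$, and at $p=p_u$ it has a.s. exactly one infinite cluster. Moreover, for every edge $\{x,y\}$ and every $p\le p_u$,*
$$\mathbf P[\,x\text{ and }y\text{ lie in distinct infinite $p$-open clusters}\,]\le C_r\,(p_u-p)^2. \tag{2.2}$$

**Corollary 2.5.** *Every finitely generated group embeds in a group that has a Cayley graph with the following properties: $p_u<1$, there is a unique infinite cluster at $p_u$, and the FMSF has infinitely many trees. There is also a hyperbolic group with such a Cayley graph.*

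*Remark.* The argument needs $r$ to be large, and says nothing about other generating sets of $\Gamma$. Enlarging the generating set to reach a perturbative regime is an idea of Pak and Smirnova-Nagnibeda [PS].

Here is an outline of the proof. If all $K$-edges were open, we would have percolation on Farey graphs, which is solved by duality and has threshold $1/2$ (compare [BSZ]). For large $r$ each hub is almost connected. However, its exceptional vertices allow distinct clusters to cross one another. Let $q$ be the probability of an *arm*, that is, of an interface between clusters that continues to infinity ahead of a given arrow.

1. The gluing lemma shows that arms can be separated from one another at bounded cost. Hence three distinct clusters meet at a given face with probability at least $cq^3$. A crossing requires four arms and an exceptional vertex, so crossings have density at most $\varepsilon q^4$, where $\varepsilon\to0$ as $r\to\infty$.

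2. A dimension count shows that merging all infinite clusters requires new connections whose density is at least that of triple points minus that of crossings. At $p_u$ an arbitrarily small increase of $p$ merges them, so $q=0$.

## 3. Gluing and Arm Estimates

In this section $p\ge1/3$ and $r$ is large. A vertex is *stray* if its cluster of open $K$-edges is finite.

### 3.1. Cores and stray vertices

**Lemma 3.1.** *There is $\delta=\delta(r)$, with $\delta D^m\to0$ as $r\to\infty$ for every $m$, such that the following hold.*

1. *Almost surely, each hub contains exactly one infinite cluster of open $K$-edges.*
2. *For every finite $Z\subset\Gamma$, all vertices of $Z$ are stray with probability at most $\delta^{|Z|}$.*

*Proof.* For Item 1 we use a simulation argument of the kind used in [LS]. To each edge $\{x,xt\}$ of $\mathrm{Cay}(K,T)$ associate the edge-disjoint paths $(x,xg,xt)$, for $g\in B_{r-1}\setminus\{1,t\}$. A given $K$-edge is used in this way by at most $m=2|T|$ edges of $\mathrm{Cay}(K,T)$.

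At $p=1/3$, replace each $K$-edge by $m$ parallel copies, each open with probability $s=1-(2/3)^{1/m}$, and give different copies to different users. The edges of $\mathrm{Cay}(K,T)$ are then simulated independently, each with probability $1-(1-s^2)^{|B_{r-1}|-2}$. For large $r$ this exceeds $p_u(\mathrm{Cay}(K,T))$. Connection probabilities within a hub are then bounded below for all $p\ge1/3$, and Proposition 2.1 applies.

For Item 2, nonamenability gives $\eta>0$ such that $|UB_1|\ge(1+\eta)|U|$ for all finite $U\subset\Gamma$. So at least $h|U|$ of the $K$-edges leave $U$, where $h=(1+\eta)^r-1$. If all vertices of $Z$ are stray, the union $U$ of their $K$-clusters is finite, and every $K$-edge leaving $U$ is closed. Encoding $U$ by a search started from $Z$ shows that there are at most $\binom{Dn}{n-|Z|}\le(eD)^n$ possible sets $U$ of size $n$. The probability is therefore at most
$$\sum_{n\ge|Z|}\big(eD(2/3)^h\big)^n\le\delta^{|Z|},\qquad \delta:=2eD(2/3)^h .$$
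The decay of $\delta$ follows because $\log D=O(r)$. ∎

We call the infinite cluster of Item 1 the *core* of the hub $L$, and denote it by $L_\infty$. Let $\mathcal F_L$ be the $\sigma$-field generated by the states of the $K$-edges of $L$.

Since $\delta D<1$, there is a.s. no infinite self-avoiding path of stray vertices. Hence every infinite cluster of $G$ contains a core.

The *color* of a hub is the cluster of $G$ that contains its core. An $F$-edge is *monochromatic* or *bichromatic* according to the colors of its end hubs. For an arrow $\vec e$ with end hubs $L,L'$, define two arm events:
$$\mathcal Q(\vec e)=\{\text{no open path in }N(\vec e)\text{ joins }L_\infty\text{ to }L'_\infty\},$$
$$\mathcal W(\vec e)=\{\text{no open path in }N(\vec e)\text{ joins }L\text{ to }L'\}.$$
The event $\mathcal Q(\vec e)$ occurs whenever $e$ is bichromatic. The smaller event $\mathcal W(\vec e)$ has the advantage of depending only on $N(\vec e)$.

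Let $q$ and $w$ be the maxima of $\mathbf P[\mathcal Q(\vec e)]$ and $\mathbf P[\mathcal W(\vec e)]$ over the six $\Gamma$-orbits of arrows. If $q=0$, then all hubs have the same color, and so
$$q=0\quad\Longrightarrow\quad\text{there is a.s. exactly one infinite cluster.}\tag{3.1}$$

### 3.2. The gluing lemma

Fix an arrow $\vec e$ with end hubs $L,L'$, and use the notation of (2.1). Set $\lambda=3/4$ and
$$n(m)=\#\{1\le k\le m: y_k\in L_\infty\}.$$
If $n(m)<m/2$, then by (G2) more than $m/12$ of the distinct vertices among $y_1,\dots,y_m$ are stray. This has probability at most $2^m\delta^{m/12}\le2^{-m}$. Consequently
$$\|\lambda^{n(m)}\|_8\le\lambda^{m/2}+2^{-m/8}\le2^{1-m/8}.\tag{3.2}$$

Let $B$ be either $L'$ or $L'_\infty$. Say that $B$ *reaches* a set if the two are joined by an open path in $N(\vec e)$ that uses no edge $f_k$. Let $\mathcal A_m$ be the event that $B$ reaches $M_m$ but no open path in $N(\vec e)$ joins $B$ to $L_\infty$.

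**Lemma 3.2** (Gluing lemma along a fan). *For $0\le i\le m$,*
$$\mathbf P[\mathcal A_m\mid\mathcal F_L]\le\lambda^{n(m)},\qquad \mathbf P[\mathcal A_m\cap\mathcal Q(\vec g_i)\mid\mathcal F_L]\le\lambda^{n(m)-2}\,q .$$
*If $i\ge1$, the second bound also holds conditionally on $\mathcal F_L\vee\mathcal F_{L'}$.*

*Proof.* For $k\ge1$ put
$$E_k=N(\vec g_0)\cup M_1^+\cup\dots\cup M_{k-1}^+\cup N(\vec g_{k-1}).$$
Let $\mathcal G_k$ be generated by $\mathcal F_L$, $\mathcal F_{L'}$ and the states of the edges in $E_k\cup\{f_1,\dots,f_{k-1}\}$. Let $u_k$ be the first vertex of $M_k$, in a fixed enumeration, that is joined to $B$ by an open path in $E_k$, if there is one. Then $u_k$ is $\mathcal G_k$-measurable. By the chain structure, $u_1,\dots,u_m$ all exist on $\mathcal A_m$.

We try to glue at $M_k$. The attempt *succeeds* if $f_k$ is open, and both $u_k$ and the endpoint of $f_k$ in $M_k$ belong to the core of $M_k$. Let $\mathcal B_k\in\mathcal G_{k+1}$ be the event that $u_k$ exists and the attempt fails. The edge $f_k$ and the $K$-edges of $M_k$ are independent of $\mathcal G_k$, so
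$$\mathbf P[\mathcal B_k\mid\mathcal G_k]\le1-p+2\delta\le\lambda .$$
A successful attempt joins $B$ to $y_k$. Thus $\mathcal A_m$ implies $\mathcal B_k$ for every $1\le k\le m$ with $y_k\in L_\infty$. Successive conditioning gives the first bound.

For the second bound, discard the attempts $k=i$ and $k=i+1$. The event $\mathcal Q(\vec g_i)$ depends only on $N(\vec g_i)$ and the $K$-edges of $M_i$ and $M_{i+1}$. It is therefore $\mathcal G_{i+2}$-measurable. It is independent of $\mathcal G_i$ if $i\ge1$, and independent of $\mathcal F_L$ if $i=0$. Successive conditioning now gives one factor $q$ and at least $n(m)-2$ factors $\lambda$. ∎

Suppose that $B$ is not joined to $L_\infty$ in $N(\vec e)$. By the first bound and (3.2), $B$ a.s. reaches only finitely many of the hubs $M_k$. Since $B$ contains the core of $M_0$, there is a largest $i\ge0$ such that $B$ reaches the core of $M_i$. For this index,
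$$\mathcal A_i\cap\mathcal Q(\vec g_i)\text{ occurs.}\tag{3.3}$$

**Corollary 3.3.**

1. [Decoupling] *For every arrow with end hubs $L,L'$, there is a random variable $R$ with $\|R\|_8\le C$ such that $\mathbf P[\mathcal Q(\vec e)\mid\mathcal F_L\vee\mathcal F_{L'}]\le Rq$.*
2. [Separation] *We have $q\le w+C\sqrt\delta\,q$. In particular, $q\le2w$.*

*Proof.* For Item 1, take $B=L'_\infty$ and set $R_1=\sum_{i\ge0}\lambda^{n(i)-2}$. By (3.2), $\|R_1\|_8\le C$. Summing over $i$ in (3.3) gives
$$\mathbf P[\mathcal Q(\vec e)\mid\mathcal F_L]\le R_1q,\qquad
\mathbf P[\mathcal Q(\vec e)\mid\mathcal F_L\vee\mathcal F_{L'}]\le\mathbf P[\mathcal Q(\vec g_0)\mid\mathcal F_{L'}]+R_1q .$$
It remains to apply the first inequality to the arrow $\vec g_0$ and its end hub $L'$.

For Item 2, let $\mathcal E(B,L)$ be the event that $B$ is joined in $N(\vec e)$ to $L$ but not to $L_\infty$. On this event, follow an open path from $B$ until it first enters $L$. It does so through some $f_j$. Then $y_j$ is stray and $B$ reaches $M_j$. With $i$ as in (3.3) and $m=\max(i,j)$, the event $\mathcal A_m\cap\mathcal Q(\vec g_i)$ occurs. By Lemma 3.2, Cauchy–Schwarz and (3.2),
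$$\mathbf P[\mathcal E(B,L)]\le q\sum_{m\ge0}(m+1)\,\mathbf E\big[\lambda^{n(m)-2};\ y_j\text{ is stray for some }j\le m\big]\le C\sqrt\delta\,q .$$

Now suppose that $\mathcal Q(\vec e)$ occurs and $\mathcal W(\vec e)$ does not. If $L'_\infty$ is joined to $L$, then $\mathcal E(L'_\infty,L)$ occurs. Otherwise $L$ is joined to $L'$ but not to $L'_\infty$, which is the event $\mathcal E(L,L')$. The bound above applies to both events, with the roles of the two hubs exchanged for the second. ∎

### 3.3. Triple points

A face is a *triple point* if its three corners have three different colors.

**Proposition 3.4.** *For $p\in[\frac13,\frac34]$, each face is a triple point with probability at least $(q/128)^3$. There are infinitely many infinite clusters for $p\in[\frac13,\frac12)$, and $\frac12\le p_u\le\frac34$.*

*Proof.* Let $\vec e\,'$ be a child of $\vec e$. Any path in $N(\vec e)\setminus\{e\}$ between the end hubs of $e$ contains a path in $N(\vec e\,')$ between the end hubs of $e'$. Hence
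$$\mathbf P[\mathcal W(\vec e)]\ge(1-p)\,\mathbf P[\mathcal W(\vec e\,')].$$
By (G3), every orbit of arrows appears within three generations of any given arrow. So every arrow satisfies $\mathbf P[\mathcal W(\vec e)]\ge w/64\ge q/128$.

The three arrows pointing out of a face have disjoint sets $N(\cdot)$, so their events $\mathcal W$ are independent. If all three occur, no open path joins two different corners. This proves the first claim.

If $p<1/2$, the closed $F$-edges percolate on the dual tree. An infinite line of descent of closed arrows starting at $\vec e$ forces $\mathcal W(\vec e)$, by the first observation of the proof. So $w>0$, and triple points have positive probability. The number of infinite clusters is a.s. constant and lies in $\{0,1,\infty\}$ [NS], so it is infinite. Proposition 2.1 gives $p_u\ge1/2$.

Finally, $\mathcal W(\vec e)$ implies that $e$ is closed and that $\mathcal Q$ occurs for one of the two children. Thus $w\le2(1-p)q$. At $p=3/4$, Corollary 3.3 gives $(1-C\sqrt\delta)\,q\le w\le q/2$. So $q=0$, and $p_u\le3/4$ by (3.1). ∎

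### 3.4. Crossings

Let $\gamma$ be a self-avoiding path in $G$, not necessarily open. We say that $\gamma$ is *split* if:

- its two endpoints lie in cores, and all its other vertices are stray;
- the hubs of its endpoints are not joined by a path of monochromatic edges in $\hat G$.

Open split paths are the connections that the planar picture does not account for.

**Lemma 3.5.** *If $\gamma$ has $n\ge1$ edges, then*
$$\mathbf P[\gamma\text{ is split}]\le(Crn^2)^2\,\delta^{(n-1)/2}q^2,$$
$$\mathbf P[\gamma\text{ is split and open}]\le(Crn^2)^4\,\delta^{(n-1)/2}q^4 .$$
*The second probability is zero when $n=1$.*

*Proof.* A single open edge between two cores is either a $K$-edge or monochromatic, which gives the last claim. We may assume that $\gamma$ contains an $F$-edge, since otherwise it cannot be split.

*Step 1: surrounding $\gamma$ by polygons.* Consider two $F$-edges of $\gamma$ that lie in the same sheet and are consecutive among the edges of $\gamma$ in that sheet. Since hubs and sheets form a tree, they share a hub $M$. Their endpoints in $M$ have the form $y$ and $yz^k$.

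Between $y$ and $yz^k$, the path consists of $K$-edges of $M$ and excursions out of $M$. Each excursion leaves and returns through a single sheet. Suppose it does so by two edges that are $l$ places apart in the sequence of (G2). Then it visits the other end hubs of all edges in between, so its length is at least $l$. Its endpoints differ by $z^j$ with $|j|\le l$. It follows that $|z^k|_T\le Crn$, and hence $|k|\le Crn$ because $z$ is undistorted.

By (G2), the two edges are thus linked by at most $Crn$ faces around $M$. So in each sheet used by $\gamma$ we can choose a set of faces that is connected in the dual tree and covers the edges of $\gamma$ in that sheet, with at most $Crn^2$ faces in total.

Each such set is a triangulated polygon, whose boundary cycle passes through all of its corners. The union of the polygons is connected, and every hub visited by $\gamma$ is a corner. Regard the sides of the polygons as arrows pointing outwards. The polygons in different sheets are attached to one another at corners. Therefore the sets $N(\vec e)$ of different sides are disjoint, and none of them contains a $K$-edge of a corner.

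*Step 2: counting bichromatic sides.* A polygon cannot have exactly one bichromatic side. If $\gamma$ is split, some side is bichromatic, and so at least two are.

Suppose that $\gamma$ is split and open, so that its end hubs have the same color. We claim that at least four sides are bichromatic. If not, all bichromatic sides belong to a single polygon. They cut its boundary into two or three monochromatic arcs, whose colors are pairwise different. Every corner is joined to one of these arcs by monochromatic sides. Two corners of the same color are joined to the same arc, and hence to each other. This contradicts the assumption that $\gamma$ is split.

*Step 3: the estimate.* Fix $k\in\{2,4\}$ sides, and condition on the $K$-edges of all corners. This determines whether the interior vertices of $\gamma$ are stray, and makes the $k$ events $\mathcal Q(\vec e)$ independent. By Corollary 3.3, Lemma 3.1 and Hölder's inequality, the probability that the interior vertices are stray and the $k$ sides are bichromatic is at most
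$$\mathbf E\big[\mathbf 1_{\{\text{interior vertices are stray}\}}R^{(1)}\cdots R^{(k)}\big]\,q^k\le C^k\delta^{(n-1)/2}q^k .$$
Here $R^{(1)},\dots,R^{(k)}$ are the variables that Corollary 3.3 assigns to the chosen sides. Summing over the at most $(Crn^2)^k$ choices of sides completes the proof. ∎

## 4. Proof of Theorem 2.4

Fix $p\in[\frac13,p_u]$ and $p'>p_u$. Cores, colors, split paths and $q$ all refer to the parameter $p$. The next lemma is proved in Section 4.1.

**Lemma 4.1.** *With the sum taken over the self-avoiding paths starting at the identity,*
$$(q/128)^3\le\sum_\gamma\mathbf P[\gamma\text{ is split and $p'$-open}] .$$

We first deduce the theorem. Given the $p$-open edges, a path that is not $p$-open is $p'$-open with probability at most $(p'-p)/(1-p)\le4(p'-p)$. There are at most $D^n$ paths of length $n$. So Lemmas 4.1 and 3.5 give
$$(q/128)^3\le\varepsilon_r\,q^4+C_r(p'-p)\,q^2,\qquad \varepsilon_r=\sum_{n\ge2}D^n(Crn^2)^4\delta^{(n-1)/2}.$$
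Since $r\le D$, Lemma 3.1 shows that $\varepsilon_r\to0$. Take $r$ so large that $\varepsilon_r\le\frac12\,128^{-3}$. As $q\le1$, the first term on the right can be absorbed on the left. Letting $p'\downarrow p_u$, we obtain
$$q\le C_r(p_u-p).\tag{4.1}$$
At $p=p_u$ this says that $q=0$, and uniqueness follows from (3.1).

To prove (2.2), suppose that the neighbors $x$ and $y$ lie in distinct infinite clusters. Join each of them to a core by a shortest open path. These two paths and the edge $\{x,y\}$ form a split path. At most $2nD^{n-1}$ paths of length $n$ contain a given edge, so Lemma 3.5 bounds the probability by $C_rq^2$. Now apply (4.1). For $p<1/3$ the bound holds after increasing $C_r$, because $p_u-p\ge1/6$. ∎

*Proof of Corollary 2.5.* Given a finitely generated group $H$, take $K=H\times F_2\times\mathbb Z^2$, and let $z$ be a standard generator of $\mathbb Z^2$. Then $K$ is nonamenable and $z$ is undistorted. For a product generating set we have $p_u\le p_u(\mathbb Z^2)=1/2$ [HPS]. So Theorem 2.4 applies.

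The group $\Gamma$ contains $K$, so it is not treeable by Proposition 2.3. Hence the FMSF of $G_r$ is not a.s. connected. By Propositions 3.4 and 2.2, it has infinitely many trees.

For a hyperbolic example, let $K$ be a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$, and let $z\ne1$. This is a hyperbolic Kazhdan group, so $z$ is undistorted, and $p_u<1$ by [LS]. The argument above applies unchanged. The subgroup $\langle aba^{-1}b^{-1}\rangle$ is malnormal in $F$, so $\Gamma$ is hyperbolic by the combination theorem [BF]. ∎

### 4.1. Proof of Lemma 4.1

Suppose that $\Gamma$ acts freely on a countable set $J$, and that $A\subset J$ is a random subset with invariant law. The *intensity* of $A$ is $\sum_j\mathbf P[j\in A]$, where $j$ runs over representatives of the orbits. The next lemma is a standard property of von Neumann dimension, and we include the short proof.

**Lemma 4.2.** *Let $\Gamma$ act freely on $I$ and $J$, with $d<\infty$ orbits on $I$. Let $(v_j)_{j\in J}$ be an equivariant family of finitely supported vectors in $\ell^2(I)$. Let $A\subset J$ be a random subset with invariant law, such that $\{v_j:j\in A\}$ a.s. spans a dense subspace. Then $A$ has intensity at least $d$.*

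*Proof.* Let $J_n$ be the union of the first $n$ orbits of $J$. The map $\mathbf 1_j\mapsto\mathbf 1_{\{j\in A\}}v_j$ defines a bounded operator from $\ell^2(J_n)$ to $\ell^2(I)$. Let $U$ be the partial isometry in its polar decomposition. Then $\Pi_n=UU^*$ is the projection onto the closed span of $\{v_j:j\in A\cap J_n\}$, and $\|U\mathbf 1_j\|^2\le\mathbf 1_{\{j\in A\}}$.

The quantity $\mathbf E[U_{ij}^2]$ is invariant under the diagonal action of $\Gamma$. Therefore
$$\sum_{i\in I/\Gamma}\mathbf E\langle\Pi_n\mathbf 1_i,\mathbf 1_i\rangle=\sum_{i\in I/\Gamma}\sum_{j\in J_n}\mathbf E[U_{ij}^2]=\sum_{j\in J_n/\Gamma}\mathbf E\|U\mathbf 1_j\|^2\le\text{intensity of }A .$$
The left side increases to $d$ as $n\to\infty$. ∎

*Proof of Lemma 4.1.* Let $I$ be the set of $F$-edges, oriented by their generators, so that $d=3$. Every path in $G$ defines a vector in $\ell^2(I)$, namely the signed sum of its $F$-edges. Let $V$ be the linear span of:

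1. the monochromatic edges;
2. the boundaries of the faces that have a bichromatic side;
3. the paths that are split and $p'$-open.

We claim that $V$ a.s. contains every edge. By Items 1 and 2 it contains all face boundaries, and so it contains all cycles of $\hat G$ by (G1).

Let $e$ be an $F$-edge. Since $p'>p_u$, the cores of its end hubs are joined by a $p'$-open self-avoiding path. Cut this path at each of its visits to a core. A piece that is split lies in $V$ by Item 3. A piece that is not split can be completed to a closed path of $\hat G$ by monochromatic edges, so it lies in $V$ as well. The whole path differs from $e$ by a closed path of $\hat G$. Thus $e\in V$, as claimed.

Let $\beta$ be the intensity of bichromatic edges. Let $\phi_k$ be the intensity of faces with exactly $k$ bichromatic sides, and note that $\phi_1=0$. Let $\sigma$ be the sum in the statement of Lemma 4.1, which is the intensity of the paths in Item 3. Lemma 4.2 gives
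$$3\le(3-\beta)+(\phi_2+\phi_3)+\sigma .$$
Each edge lies in two faces, so $2\beta=2\phi_2+3\phi_3$. It follows that $\sigma\ge\phi_3/2$. The faces counted by $\phi_3$ are the triple points, and there are two orbits of faces. Proposition 3.4 therefore gives $\phi_3/2\ge(q/128)^3$. ∎
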